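\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\osc}{\mathrm{osc}}

\title{Symplectic triangulation of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,\om)$ be a closed symplectic $4$-manifold. We show that $M$ has a smooth triangulation on each simplex of which $\om$ has constant coefficients.
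\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The triangulation problem}

By a theorem of Whitehead \cite{Wh40}, every closed smooth manifold can be assembled from finitely many linear simplices. Eliashberg proposed to develop symplectic topology in this piecewise linear (PL) setting, and the proposal was taken up by Bertelson and Distexhe \cite{BD}. Their first question is whether Whitehead's theorem has a symplectic counterpart: can one choose the triangulation so that the symplectic form is constant on every simplex?

It is shown in \cite{BD} that the answer is positive for volume forms, and hence for surfaces and products of surfaces. It is also shown there that every symplectic form can be approximated by piecewise constant ones, but it is left open whether any of these approximations is equivalent to the original form. The other results in this direction are also approximation theorems. Gratza \cite{Gra98} approximated compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ by PL symplectic maps, and Jauberteau, Rollin and Tapie \cite{JRT,Ro} approximated isotropic $2$-tori by polyhedral ones. As explained in \cite{BD,JR}, the obstacle to exact statements is the failure of Moser's method, whose vector field is discontinuous along the faces of a triangulation.

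In this paper we solve the triangulation problem for all closed symplectic manifolds of dimension four.

\subsection{Main results}

A \emph{smooth triangulation} of a closed manifold $M$ is a homeomorphism $h:|K|\to M$ from a finite simplicial complex which is a smooth embedding on each closed simplex and whose piecewise linear tangent map at each point is injective.

\begin{definition}[\cite{BD}]
A \emph{symplectic triangulation} of $(M,\om)$ is a smooth triangulation $h:|K|\to M$ such that $h^*\om$ has constant coefficients in the affine coordinates of each simplex.
\end{definition}

\begin{theorem}\label{thm:main}
Every closed symplectic $4$-manifold admits a symplectic triangulation.
\end{theorem}

The piecewise constant form can be specified in advance. Start with any smooth triangulation $h:|K_0|\to M$ and let $K$ be a crystalline subdivision of $K_0$, see Section \ref{sec:approx}. On each simplex of $K$ there is a unique constant $2$-form which has the same integrals as $h^*\om$ over the $2$-dimensional faces. Together these make up a piecewise constant form $\om_K$, which is the approximation studied in \cite{BD}.

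\begin{theorem}\label{thm:precise}
Let $(M,\om)$ be a closed symplectic $4$-manifold. If the crystalline subdivision $K$ is sufficiently fine, then there are a subdivision $\wt K$ of $K$ and a smooth triangulation $\wt h:|\wt K|\to M$ such that $\wt h^*\om=\om_K$. Moreover, the $C^0$-distance between $\wt h$ and $h$ is at most a constant times the mesh of $K$.
\end{theorem}

Thus $(M,\om)$ is tiled by finitely many symplectically embedded linear simplices of $\R^4$, which are glued to each other by affine maps. Since a product of simplices can be triangulated linearly, we also obtain:

\begin{cor}
Any product of closed symplectic manifolds of dimension at most four admits a symplectic triangulation.
\end{cor}

\begin{remark}
We do not settle the problem for general manifolds of dimension $\geq 6$. The dimension is used twice. First, faces of codimension three are edges, so along them we only need paths of local models, and not families with more parameters. Second, the last step of the proof relies on the Gromov--McDuff characterization of the standard $\R^4$.
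\end{remark}

\subsection{Earthquakes and positivity}\label{sec:strategy}

We will not apply Moser's method on $|K|$. Instead we construct a smooth structure on $|K|$ which is compatible with a subdivision and in which $\om_K$ is a smooth form. Only then do we compare the result with $M$.

The construction adapts an idea from the arborealization theorem of \'Alvarez-Gavela, Eliashberg and Nadler \cite{AGEN20}. This idea, which goes back to \cite{AGEN19}, is to build deformations out of \emph{earthquakes}. These create rank one jumps of the tangent plane, called \emph{ridges}, along hypersurfaces called \emph{faults}. Our use of ordering and convexity resembles the way \cite{AGEN20} controls the interaction of many strata by a \emph{positivity} condition on their order. Such a condition is convex, and it supplies transversality which would otherwise have to be arranged separately.

The simplest example is the map of $\R^4$ which replaces $p_1$ by $p_1+a\max(q_1,0)$. Its graph is a Lagrangian with a ridge along the fault $\{q_1=0\}$. If two PL Darboux charts differ by this map, one can pass from the smooth structure of the first chart to that of the second by letting the strength $a$ vary along the fault. The fault stays flat, as it must if it is to be part of a triangulation.

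Now compose two earthquakes whose faults cross. Varying the strength of the inner one will in general bend the preimage of the outer fault. So the factors of a composition can only be switched off one at a time, starting from the outside, and the problem is to find suitable factorizations. Along a triangle the possible local models are described by cyclically ordered tuples of rays, which form a convex set. Along an edge the local model is a pair of area-preserving PL maps of the plane. We factor such a map by sweeping it with lines. On each line it is an ordered product of earthquakes, because a single sector of directions is positively transverse to all the faults at once. The discrepancy between the two planes lies in a nilpotent group, and we remove it by rescaling one half of the edge.

Some further ingredients have well-known precedents. Induction over skeleta is also the scheme used for volume forms in \cite{BD}. The parametrization in Lemma \ref{lem:odd} is familiar from the theory of frieze patterns \cite{MOST}. Area-preserving PL maps of the plane, and the relations among transvections at their vertices, were studied by Greenberg \cite{Gre98}. Playing scale invariance against polynomial behavior under dilation is a standard device in scissors congruence \cite{Sa79}.

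\subsection{Structure of the article}

In Section \ref{sec:cones} we study the local models along faces of codimension at most two. In Section \ref{sec:edge} we prove the factorization result for edges. In Section \ref{sec:smoothings} we show that any smooth family of local models along a face comes from an actual smooth structure. In Section \ref{sec:model} we construct PL Darboux charts for $\om_K$. Finally, in Section \ref{sec:proof} we smooth $(|K|,\om_K)$ and identify the result with $(M,\om)$.

\section{Conical symplectic maps}\label{sec:cones}

In this section we introduce the local models and deform them without moving their faults. We give $\R^4$ the form $\om_0=\sum dp_i\wedge dq_i$ and the Euclidean metric.

\subsection{Fans}

A \emph{fan} is a finite subdivision of a vector space into convex polyhedral cones, which may contain lines. Its cones of codimension $0$ and $1$ are called \emph{chambers} and \emph{walls}. For a linear subspace $T$, a \emph{$T$-fan} is a fan all of whose cones contain $T$. The \emph{tangent fan} $\Sigma_x$ of a fan $\Sigma$ at a point $x$ consists of the tangent cones at $x$ of those cones which contain $x$.

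\begin{definition}
A \emph{conical map} is a homeomorphism $c$ of $\R^4$, or of a symplectic plane, which coincides on each chamber $\sigma$ of some fan with a linear symplectic map $c_\sigma$. Its \emph{oscillation} is
$$\osc(c)=\max_{\sigma,\sigma'}\|c_\sigma^{-1}c_{\sigma'}-\Id\|.$$
We denote by $\cC(T)$ the group of conical maps of $\R^4$ which commute with the translations in $T$. For a $T$-fan $\Delta$, we denote by $\cC(T,\Delta)$ the set of elements of $\cC(T)$ which are linear on the chambers of $\Delta$.
\end{definition}

A family in $\cC(T,\Delta)$ is called smooth if the matrices $c_\sigma$ vary smoothly. Note that a conical map which is linear on the chambers of a $T$-fan $\Delta$ becomes an element of $\cC(T,\Delta)$ after composing it with the inverse of one of its linear pieces. This does not change its oscillation.

\subsection{Coisotropic faces}

\begin{lemma}\label{lem:convex}
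If $T$ is a hyperplane or a Lagrangian plane, then $\cC(T,\Delta)$ is convex and $\osc$ is a convex function on it.
\end{lemma}

\begin{proof}
The linear symplectic maps which fix $T$ pointwise are the maps $\Id+B$, where $B$ is the Hamiltonian field of a quadratic form on $\R^4/T$. Each such $B$ vanishes on $T$ and takes values in $T$. Hence $\cC(T,\Delta)$ consists of the time one maps of the $C^1$ functions on $\R^4/T$ which are quadratic forms on the chambers. Moreover $c_\sigma^{-1}c_{\sigma'}-\Id=B_{\sigma'}-B_\sigma$.
\end{proof}

\subsection{Symplectic faces}

Let $T$ be a symplectic plane. An element of $\cC(T)$ is the product of $\Id_T$ with a conical map of the symplectic complement $T^\om$, and a $T$-fan is given by a collection of rays in $T^\om$.

\subsubsection{The positive zone}

\begin{lemma}\label{lem:odd}
Suppose that $\Delta$ has an odd number $k$ of rays and that all its sectors have angle $<\pi$. Then $\cC(T,\Delta)$ is diffeomorphic to the product of a circle with a convex set, and the rotations of $T^\om$ act by rotating the circle.
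\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ span the rays, in positive cyclic order. An element of $\cC(T,\Delta)$ is the same as a tuple $w_1,\dots,w_k$ which goes once around the origin and satisfies $\om_0(w_i,w_{i+1})=\om_0(v_i,v_{i+1})$ for all $i$ mod $k$. The directions of the $w_i$ are determined by the direction of $w_1$ and by the consecutive angles $\gamma_i$, which lie in the convex set $\{0<\gamma_i<\pi,\ \sum\gamma_i=2\pi\}$. Given any such directions, the remaining equations prescribe the sums $\log|w_i|+\log|w_{i+1}|$. Since $k$ is odd, they have a unique solution.
\end{proof}

\subsubsection{Paths of small oscillation}

\begin{lemma}\label{lem:small}
For every $m$ there are $\eps,C>0$ with the following property. Let $T$ be a symplectic plane, let $\Delta$ be a $T$-fan with at most $m$ rays, and let $c\in\cC(T,\Delta)$ be the identity on one chamber, with $\osc(c)\leq\eps$. Then after adding three rays to $\Delta$ one can join $c$ to $\Id$ by a smooth path in $\cC(T,\Delta)$ of oscillation at most $C\osc(c)$.
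\end{lemma}

\begin{proof}
We have $T^\om=JT^\perp$, where $J$ is the standard complex structure. A skew endomorphism of a plane is a multiple of a rotation, so the orthogonal projection $T^\om\to T^\perp$ is a similarity. Its inverse is the restriction to $T^\perp$ of the projection onto $T^\om$ along $T$. Hence the oscillation of an element of $\cC(T)$ is that of its restriction to $T^\om$ multiplied by a constant $\geq1$ depending only on $T$. It therefore suffices to prove the statement in the Euclidean plane $T^\om$.

Add three new rays at mutual angles $2\pi/3$. Let $v_1,\dots,v_k$ be the unit vectors of all the rays, in cyclic order starting from a sector on which $c=\Id$, and put $N_i(y)=\det(v_i,y)v_i$. Across the $i$th ray the linear piece is multiplied on the right by $\Id+a_iN_i$, and
$$(\Id+a_1N_1)\cdots(\Id+a_kN_k)=\Id .$$
Conversely, every small solution of this equation defines a continuous piecewise linear map with derivative close to $\Id$, hence a conical map.

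The $N_i$ of the three new rays form a basis of $\mathfrak{sl}_2$. By the implicit function theorem, the small solutions form a Lipschitz graph over the strengths $a_i$ of the old rays. The constants depend only on $m$, since the tuples $(v_i)$ range over a compact set. The path is obtained by scaling the old strengths to zero.
\end{proof}

\subsection{Removability}

\begin{definition}
A conical map is \emph{removable in a fan} $\Delta$ if it can be joined to a linear map by a smooth path of conical maps, all linear on the chambers of $\Delta$.

A conical map $c$ is \emph{removable over a subset} $U\subset\R^4$ if it is linear on the chambers of a fan $\Sigma$ such that, for every $x\in U$, the tangent map $c_x$ is removable in $\Sigma_x$.
\end{definition}

Both conditions persist when the fan is refined.

\begin{lemma}\label{lem:removable}
The following properties hold.
\begin{enumerate}
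\item If $\dim T\geq2$, every $T$-fan $\Delta$ is refined by a $T$-fan in which all elements of $\cC(T,\Delta)$ are removable.
\item Every $c\in\cC(T)$ is removable over $\R^4$ if $\dim T=2$, and over $\R^4\setminus T$ if $\dim T=1$.
\item If $c'$ is removable over $U$ and $c$ is removable over $c'(U)$, then $c\circ c'$ is removable over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (1) follows from Lemmas \ref{lem:convex} and \ref{lem:odd}.

For (2), take a $T$-fan on whose chambers $c$ is linear. Each point in question lies in the relative interior of a cone of dimension $\geq2$. Apply (1) to the span and the tangent fan of each such cone, and cut the original fan by the hyperplanes spanned by all the resulting walls.

For (3), let $\Sigma$ and $\Sigma'$ be fans for $c$ and $c'$ as in the definition. Refine $\Sigma'$ so that $c'$ maps each of its chambers into a chamber of $\Sigma$. If $c^s$ is a path which removes $c_{c'(x)}$, then $c^s\circ c'_x$ is linear on the chambers of $\Sigma'_x$ for every $s$. This path ends at the composition of $c'_x$ with a linear map, and we continue it by removing $c'_x$.
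\end{proof}

\section{Factorization along an edge}\label{sec:edge}

In this section we treat the local models along an edge. Write $\R^4=\R^2_{q,p}\times\R^2_y$, let $E$ be the $p$-axis, and let $E_\pm=E\cap\{\pm p>0\}$. Our goal is the following.

\begin{prop}\label{prop:edge}
For every $m$ there is $\eps>0$ with the following property. Let $\Delta$ be an $E$-fan with at most $m$ walls, and let $g\in\cC(E,\Delta)$ have all its linear pieces within $\eps$ of $\Id$. Then there is a conical map $\Psi$ which coincides with $g$ near $E_+$ and is removable over $\R^4\setminus\overline{E_+}$.
\end{prop}

We do not claim that $\Psi$ is close to the identity.

\subsection{Ordered products of earthquakes}

Let $\Gamma$ be the group of homeomorphisms of $\R^2$ generated by the conical maps and the translations. It contains all area-preserving affine maps. It also contains all \emph{earthquakes}, by which we mean homeomorphisms equal to the identity on one side of a line and to an area-preserving affine map on the other side.

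\begin{lemma}\label{lem:sweep}
For every $m$ there is $\eps>0$ with the following property. Let $f$ be an area-preserving homeomorphism of $\R^2$ which is affine on the cells of a subdivision into convex polygons with at most $m$ edges in total, bounded or not. If $\|Df-\Id\|\leq\eps$, then $f\in\Gamma$.
\end{lemma}

\begin{proof}
Choose the horizontal direction so that the vertices have distinct heights and every edge makes an angle at least $\theta=\pi/3m$ with the horizontal. For an edge $e$, let $A_-$ and $A_+$ be the affine pieces of $f$ on its left and on its right. Let $s_e$ be the earthquake equal to $\Id$ on the left of the line through $e$, and to $A_-^{-1}A_+$ on its right. Take $\eps$ so small that the following maps turn every chord by less than $\theta/2$: all products of at most $m$ of the $s_e$, and all maps $A^{-1}f$, where $A$ is an affine piece of $f$.

Let $L$ be a horizontal line which misses the vertices. Suppose that it meets the edges $e_1,\dots,e_k$ and the pieces $A_0,\dots,A_k$, in this order from left to right. We claim that
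\begin{equation}\label{eq:word}
f=A_0\,s_{e_1}\cdots s_{e_k}\quad\text{on }L.
\end{equation}
Indeed, let $z\in L$ lie in the piece $A_j$. The maps $s_{e_i}$ with $i>j$ fix $z=A_j^{-1}f(z)$. For $i\leq j$ the map $A_i^{-1}f$ fixes the point $L\cap e_i$, and so it sends $z$ to the right of the line through $e_i$. Therefore $s_{e_i}(A_i^{-1}f(z))=A_{i-1}^{-1}f(z)$, which proves \eqref{eq:word}.

The horizontal lines through the vertices cut the plane into strips, which we number $0,\dots,N$ from the bottom. The word in \eqref{eq:word} depends only on the strip containing $L$, and $A_0$ is the same for all strips. Denote the $j$th word by $w_j\in\Gamma$. We construct inductively $f_j\in\Gamma$ which equals $f$ on and below the $j$th strip, and equals $w_j$ on and above it. We can take $f_0=w_0$, and we will have $f_N=f$.

Let $v$ be the vertex between the strips $j$ and $j+1$, and let $H_-$, $H_+$ be the closed half-planes below and above $v$. Write
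$$w_j=\lambda a_-\mu,\qquad w_{j+1}=\lambda a_+\mu .$$
Here $a_-$ and $a_+$ are the subwords given by the edges which reach $v$ from below and from above, and $\mu$ is given by the edges passing to the right of $v$. Let $A$ be the piece of $f$ immediately to the left of $v$. Let $\kappa\in\Gamma$ be the map which is conical about $v$ and agrees with $A^{-1}f$ near $v$. Applying \eqref{eq:word} to $\kappa$ gives $a_\pm=\kappa$ on $H_\pm$.

Let $S$ be the sector at $v$ of half-angle $\theta/2$ around the horizontal ray pointing to the right. By the choice of $\eps$, the maps $\kappa$ and $a_\pm$ are affine on $S$. Hence $a_\pm=\kappa$ on $H_\pm\cup S$. The homeomorphism $\mu$ is the identity near the horizontal ray from $v$ to the left, and it sends the ray to the right into $S$. It follows that $\mu(H_\pm)\subset H_\pm\cup S$, and so
$$\lambda\kappa\mu=w_j\ \text{ on }H_-,\qquad \lambda\kappa\mu=w_{j+1}\ \text{ on }H_+ .$$
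In particular $w_j^{-1}\lambda\kappa\mu$ is the identity on $H_-$ and preserves $H_+$. The map $f_{j+1}=f_jw_j^{-1}\lambda\kappa\mu$ then equals $f$ on $H_-$ and $w_{j+1}$ on $H_+$, as required.
\end{proof}

\subsection{A nilpotent quotient}

Let $\Gamma_0\subset\Gamma$ be the normal closure of the translations. Every element of $\Gamma$ is the product of an element of $\Gamma_0$ and a conical map. Hence $\Gamma_0$ consists exactly of the elements at bounded distance from the identity.

Given a unit vector $d$, use positively oriented orthonormal coordinates $(s,z)$ with $d=\p_s$. For a PL function $\psi$ with finitely many pieces, put
$$\sigma_{d,\psi}(s,z)=(s+\psi(z),z).$$
This shear is a product of earthquakes and an affine map, so it lies in $\Gamma$. If $\psi$ has compact support we call it a \emph{strip shear}.

\begin{lemma}\label{lem:nilpotent}
Let $R\subset\Gamma_0$ be a normal subgroup of $\Gamma$ which contains all strip shears. Then $\Gamma_0/R$ is nilpotent.
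\end{lemma}

\begin{proof}
Let $\Gamma_c\subset\Gamma_0$ be the normal subgroup of $\Gamma$ consisting of the compactly supported elements. A translation coincides on any given compact set with a strip shear. Therefore the translations centralize the normal subgroup $\Gamma_cR/R$ of $\Gamma/R$, and so does their normal closure $\Gamma_0$. It thus suffices to prove that
\begin{equation}\label{eq:third}
[\Gamma_0,[\Gamma_0,\Gamma_0]]\subset\Gamma_cR .
\end{equation}

An element $f\in\Gamma_0$ is affine on each of finitely many convex polygons. If such a polygon contains a ray of direction $d$, then the linear part of $f$ on it fixes $d$, because $f-\Id$ is bounded. Since $f$ is continuous and preserves area, we have
$$f(s,z)=(s+\varphi(z),\,z+b)$$
for $z$ in any given bounded interval and $s$ sufficiently large. Here $b$ is a constant and $\varphi$ is a bounded PL function with finitely many pieces, hence constant near $+\infty$ and near $-\infty$. Denote the right-hand side by $f_d$. Then $f\mapsto f_d$ is a homomorphism, and $f_d$ is a translation for all but finitely many $d$. If $f_d=\Id$ for every $d$, then $f$ is the identity on each unbounded polygon, so $f\in\Gamma_c$.

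It follows that for $f\in[\Gamma_0,\Gamma_0]$ each $f_d$ is a strip shear of direction $d$, and that all but finitely many of them are trivial. Taking one more commutator, we see that for $f$ in the left-hand side of \eqref{eq:third} each nontrivial $f_d$ is a product of shears of the form
\begin{equation}\label{eq:end}
\sigma_{d,\,\psi(\cdot-b)-\psi},\qquad \psi\text{ compactly supported}.
\end{equation}

Let $k(s,z)=(s,z+\beta(s))$, where $\beta$ is PL, equal to $0$ for $s\leq0$ and to $b$ for $s\geq1$. Then $k\in\Gamma_0$, and $r=k\sigma_{d,\psi}k^{-1}\sigma_{d,\psi}^{-1}$ belongs to $R$. The map $r_d$ is the shear \eqref{eq:end}. For $d'\neq d$ we have $r_{d'}=\Id$, since either $k_{d'}$ or $(\sigma_{d,\psi})_{d'}$ is trivial. Hence multiplying $f$ by finitely many elements of $R$ brings it into $\Gamma_c$. This proves \eqref{eq:third}.
\end{proof}

\begin{lemma}\label{lem:scaling}
Let $R$ be as above and let $f\in\Gamma_0$. For a positive integer $t$ put $f^{(t)}(y)=tf(y/t)$. If $f^{(t)}\in fR$ for all $t$, then $f\in R$.
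\end{lemma}

\begin{proof}
Write $f=a_1\cdots a_k$, where each $a_i$ is the conjugate of a translation by a conical map. Conical maps commute with dilations, so $f^{(t)}=a_1^t\cdots a_k^t$. Let $F(t)$ be the class of this product in $\Gamma_0/R$, for any $t\in\mathbb Z$.

For a sequence $F$ in a group put $DF(t)=F(t)^{-1}F(t+1)$. By \cite{Le98}, the sequences in a nilpotent group which are sent to the constant sequence $1$ by some power of $D$ form a group under termwise multiplication. Hence $D^jF\equiv1$ for some $j\geq1$. On the other hand, $F(0)=1$ and $F(t)=[f]$ for $t\geq1$. By induction on $j\geq 1$ we get $D^jF(t)=1$ for $t\geq1$ and $D^jF(0)=[f]^{\pm1}$. Thus $[f]=1$.
\end{proof}

\subsection{From planes to edges}

\subsubsection{The two reductions}

A map $g\in\cC(E)$ preserves the function $q$. It therefore induces area-preserving PL homeomorphisms $\rho_\pm(g)$ of the planes $\{q=\pm1\}/E=\R^2_y$. Let $G\subset\cC(E)$ be the group of those $g$ for which both $\rho_+(g)$ and $\rho_-(g)$ lie in $\Gamma$. For a positive integer $t$ set
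$$L_t(q,p,y)=(q/t,\,tp,\,y),\qquad g^{(t)}=L_t\,g\,L_t^{-1}.$$
By homogeneity $\rho_\pm(g^{(t)})=\rho_\pm(g)^{(t)}$, so this operation preserves $G$.

\begin{lemma}\label{lem:generate}
The group $G$ is generated by the groups $\cC(T)$, where $T\supset E$ is a plane, together with the elements $g^{-1}g^{(t)}$, where $g\in G$.
\end{lemma}

\begin{proof}
Let $H$ be the group generated by these elements, and let $c\in\cC(T)$ for a plane $T\supset E$. If $T$ is symplectic, then $\rho_\pm(c)$ is conical about some point. All conical maps about the origin occur when $T=\R^2_{q,p}$. If $T$ is Lagrangian, then it is spanned by $E$ and a unit vector $d\in\R^2_y$, and $\rho_\pm(c)$ is a shear of direction $d$. All translations in the direction $d$ occur, with $c$ linear. Hence $H\subset G$ and $\rho_+(H)=\rho_-(H)=\Gamma$.

It follows that $R=\rho_+(H\cap\ker\rho_-)$ is normal in $\Gamma$. If $g\in G$ and $\rho_-(g)=\Id$, then $g$ induces the identity on $\{q=0\}/E$. As $g$ is Lipschitz, this implies $\rho_+(g)\in\Gamma_0$. In particular $R\subset\Gamma_0$.

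Next, let $\sigma_{d,\psi}$ be a strip shear and let $\chi$ be a primitive of $\psi$. The function equal to $q^2\chi(z/q)$ for $q>0$ and to $0$ for $q\leq0$ is $C^1$ and piecewise quadratic. Up to sign, it generates an element of $\cC(E+\R d)$ with $\rho_+=\sigma_{d,\psi}$ and $\rho_-=\Id$. So $R$ contains all strip shears.

Now take any $g\in G$. After multiplying it by an element of $H$ we may assume $\rho_-(g)=\Id$. Then $f=\rho_+(g)$ lies in $\Gamma_0$, and $f^{-1}f^{(t)}=\rho_+(g^{-1}g^{(t)})$ lies in $R$ for every $t$. By Lemma \ref{lem:scaling} we have $f\in R$, so we may assume that $\rho_+(g)=\Id$ as well. In that case $g(q,p,y)=(q,p+a(q),y)$ for some function $a$. This map belongs to $\cC(T)$ for any Lagrangian plane $T\supset E$.
\end{proof}

\subsubsection{Rescaling half of the edge}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
We first construct a conical map of $\R^2_{q,p}$ which equals $\Id$ on $\{p\leq0\}$ and equals $L_t$ on $\{p\geq|q|\}$. Each of the two remaining sectors is spanned by vectors $a,b$ whose images $a',b'$ are already prescribed. Divide it along $a+b$, and send $a+b$ to
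$$\frac{\om_0(a,b)}{\om_0(a',b')}\,(a'+b').$$
The result preserves area on both halves. Its product with the identity of $\R^2_y$ is a map $\nu_t\in\cC(\R^2_y)$ which preserves $E_+$ and $E_-$, equals $L_t$ near $E_+$, and equals $\Id$ near $E_-$.

By Lemma \ref{lem:sweep}, the given map $g$ belongs to $G$. By Lemma \ref{lem:generate}, it is a product of factors of two kinds: elements of $\cC(T)$ for planes $T\supset E$, and elements $(k^{-1}k^{(t)})^{\pm1}$ with $k\in G$. Let $\Psi$ be the product obtained by replacing each $k^{-1}k^{(t)}$ with $k^{-1}\nu_tk\nu_t^{-1}$.

Near $E_+$ this changes nothing, so there $\Psi=g$. Near $E_-$ the new factors are the identity, so there $\Psi$ coincides with the product of the factors of the first kind. By Lemma \ref{lem:removable} it is removable over $E_-$. Finally, $\Psi$ is a product of maps each of which preserves $\R^4\setminus E$ and is removable over it. By the same lemma $\Psi$ is removable over $\R^4\setminus E$. A common refinement of the two fans completes the proof.
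\end{proof}

\section{Smoothings along a face}\label{sec:smoothings}

In this section we integrate families of conical maps to smooth structures.

\subsection{Smoothings}

Let $X$ be a PL $4$-manifold with a piecewise constant symplectic form $\om_X$. A map defined on an open subset of $X$ is called \emph{piecewise smooth} if it is continuous and is smooth on each closed cell of a linear subdivision.

\begin{definition}
A \emph{chart} is a piecewise smooth map $f$ from an open subset of $X$ to $\R^4$ such that $f^*\om_0=\om_X$ and the tangent map $f_x$ at every point $x$ is a homeomorphism. A \emph{smoothing} of an open set $U\subset X$ is a smooth structure on $U$ which has an atlas consisting of such charts.
\end{definition}

Near a point $x$, a chart differs from the bi-Lipschitz map $f_x$ by a map with small Lipschitz constant. Hence a chart is a local homeomorphism, and it defines a smoothing of its domain. In any smoothing $\om_X$ is a smooth symplectic form. If $X$ is compact and $X'$ is a smoothing of $X$, then the identity $X\to X'$ is a symplectic triangulation for a suitable subdivision.

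Smoothings form a sheaf. In particular, two smoothings which are defined near two closed sets, and agree near their intersection, determine a smoothing near the union.

\subsection{Normalized charts}

Fix a subspace $T\subset\R^4$ of dimension $1$, $2$ or $3$ and a $T$-fan $\Delta$. A chart or smoothing has \emph{faults in $\Delta$} if it is smooth on each chamber of $\Delta$. A \emph{normalized chart} along an open set $O\subset T$ is a chart $f$, defined near $O$ and with faults in $\Delta$, such that $f|_O=\Id$. Its tangent maps form a smooth family $f_x\in\cC(T,\Delta)$, $x\in O$.

\begin{lemma}\label{lem:normalize}
Every smoothing near $O$ with faults in $\Delta$ is defined by a normalized chart. If $T$ is a symplectic plane, then by changing this chart one can compose the family $f_x$ with any smooth family of rotations of $T^\om$.
\end{lemma}

\begin{proof}
In the given smoothing $O$ is a smooth submanifold, on which the symplectic form restricts to $\om_0|_T$. It is isotropic, symplectic or coisotropic. Its symplectic normal bundle is either zero or an oriented plane bundle over an open subset of a line or a plane, and so it is trivial. The neighborhood theorems \cite{We77,Go82} now give a symplectomorphism onto a neighborhood of $O$ in the standard $\R^4$ which is the identity on $O$. In the symplectic case it can be chosen to induce any given trivialization of the normal bundle.
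\end{proof}

\subsection{The extension theorem}

\begin{prop}\label{prop:extend}
Let $O\subset O'$ be open subsets of $T$ and let $A\subset O$ be closed in $O'$. Let $f$ be a normalized chart along $O$, and let $c:O'\to\cC(T,\Delta)$ be a smooth family with $c(x)=f_x$ for $x\in O$. Then there is a normalized chart $\wt f$ along $O'$ such that $\wt f=f$ near $A$ and $\wt f_x=c(x)$ for all $x\in O'$.

Moreover, along any open subset of $O'$ on which $c$ and $f$ have faults in a coarser $T$-fan, so does $\wt f$.
\end{prop}

\begin{proof}
Choose a smooth function $t:O'\to[0,1]$ which equals $1$ near $A$ and is supported in $O$. For $u\in O'$ define a chart $F^u$ near the point $u$ by
$$F^u(x)=u+\frac{f(u+t(u)(x-u))-u}{t(u)}\quad\text{if }t(u)>0,\qquad F^u=c(u)\quad\text{if }t(u)=0.$$
By Taylor's formula, $F^u(x)$ is smooth in $(u,x)$ for $x$ in each chamber. The map $F^u$ is the identity on $T$ and has tangent map $c(u)$ at $u$. It equals $f$ for $u$ near $A$. We will assemble the $F^u$ into a single chart by means of generating functions.

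Choose linear coordinates $(q,p,y)$, with $q=(q',q'')$, in which
$$\om_0=dp\wedge dq+d\lambda,\qquad T=\{q''=0,\ y=0\}.$$
Here $\lambda=\frac12(y_1dy_2-y_2dy_1)$, and $\lambda=0$ if $y$ is absent. The dimensions of $(q',q'',y)$ are $(0,1,2)$ for a line, $(1,0,2)$ for a symplectic plane, $(0,2,0)$ for a Lagrangian plane and $(1,1,0)$ for a hyperplane. In each case the chambers of $\Delta$ are defined by conditions on $(q'',y)$ alone.

Write $F^u=(Q,P,Y)$. Along $T$ we have $\p P/\p p=\Id$. We can therefore regard $p,Q,Y$ as functions of $(u,q,P,y)$, and these functions are continuous, and smooth on the \emph{same} chambers. For fixed $u$ the piecewise smooth form
$$p\,dq+Q\,dP+\lambda-Y^*\lambda$$
is closed, and it restricts to $d(q\cdot P)$ on $T$. Let $S$ be its primitive which equals $q\cdot P$ on $T$. When $u$ is allowed to vary we get
\begin{equation}\label{eq:dS}
dS=p\,dq+Q\,dP+\lambda-Y^*\lambda+H\,du,\qquad H=\p_uS+\lambda_Y(\p_uY).
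\end{equation}
The function $H$ is continuous across the walls, because the walls do not depend on $u$.

At the points of $T$ we have $p=P$, $Q=q$ and $Y=0$ for every $u$. Hence at these points the $u$-derivatives of $p,Q,Y$ vanish, and the $1$-jet of $S$ in the variables $(q,P,y)$ does not depend on $u$. It follows that, on each chamber, $H$ vanishes along $T$ together with its differential.

Now substitute for $u$ the point of $T$ with coordinates $(q',P)$, and put
$$\wt p=p+H\,\p_qu,\qquad \wt Q=Q+H\,\p_Pu .$$
Then \eqref{eq:dS} becomes $dS=\wt p\,dq+\wt Q\,dP+\lambda-Y^*\lambda$. By the previous paragraph, the $1$-jets of $\wt p,\wt Q,Y$ at a point $x\in O'$ are those of $p,Q,Y$ with $u$ frozen at $x$. In particular we can solve for $P$ as a function of $(q,\wt p,y)$ near $O'$, again without changing the chambers. The map
$$\wt f(q,\wt p,y)=(\wt Q,P,Y)$$
has faults in $\Delta$, is the identity on $O'$, and satisfies $\wt f_x=c(x)$. It is symplectic because $d(dS)=0$. Where $F^u$ does not depend on $u$ we have $H=0$ and $\wt f=F^u$, so $\wt f=f$ near $A$. The last assertion holds because the construction is local along $O'$.
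\end{proof}

\subsection{Auxiliary walls}\label{sec:aux}

We will construct smoothings by induction over the cells of a linear cell decomposition. Suppose that a smoothing is given near the boundary of a cell $\tau$, whose neighborhood is identified with an open subset of $\R^4$. By Lemma \ref{lem:normalize} and Proposition \ref{prop:extend}, in order to extend the smoothing over $\tau$ it suffices to extend its family of tangent maps. By Lemma \ref{lem:convex} this is always possible if $\tau$ is a $3$-cell or a Lagrangian $2$-cell. On the open $4$-cells we use the affine smooth structure, which any smoothing near the $3$-skeleton induces there.

For a symplectic $2$-cell $\tau$ we may have to add rays to its fan. The new rays will only be used over a compact subset of the interior of $\tau$. Choose a convex polygon $\tau_0$ in the interior of $\tau$ which is a neighborhood of this subset. For each new ray $\R_{\geq0}v$, form the \emph{auxiliary wall}
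$$W=\tau_0+[0,\theta]v .$$
For small $\theta$ the sets $W\setminus\tau_0$ lie in open $4$-cells and are pairwise disjoint. Near $\p\tau_0$ the smoothing has no fault along $W$, so we may extend it by the affine smooth structure near the rest of $\p W$. We then treat $W$ as one more $3$-cell.

\section{The piecewise linear model}\label{sec:model}

In this section we collect the properties of $\om_K$ that we need. Fix an $\om$-compatible metric on $M$ and a smooth triangulation $h:|K_0|\to M$.

\subsection{Crystalline subdivisions}\label{sec:approx}

For $\delta=2^{-l}$ let $K$ be the $l$th crystalline subdivision of $K_0$, see \cite{Wh57,BD}. We use two of its properties. Its simplices, rescaled by $1/\delta$, have only finitely many shapes as $l$ varies, and the number of simplices at a vertex is bounded. From now on all bounds and all implied constants are independent of $\delta$. We put $X=(|K|,\om_K)$.

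A \emph{Whitney form} is a collection of smooth forms on the simplices which agree after restriction to common faces.

\begin{lemma}\label{lem:primitive}
We have $\om_K-h^*\om=d\alpha$ for a Whitney form $\alpha$ with $|d\alpha|=O(\delta)$ and $|\alpha|=O(\delta^2)$.
\end{lemma}

\begin{proof}
On each simplex $h^*\om$ is within $O(\delta)$ of a constant form. The operation $h^*\om\mapsto\om_K$ is uniformly bounded and fixes constant forms, so $\gamma=\om_K-h^*\om$ is $O(\delta)$. Its pullback to the standard simplex is then $O(\delta^3)$.

Dupont \cite{Du76} constructed a homotopy operator on forms on the standard simplices which commutes with restriction to faces, and which gives a primitive of every closed $2$-form whose integrals over the triangles vanish. It is built from radial homotopy operators and multiplication by fixed forms, so it is bounded in the $C^0$-norm. Applied to $\gamma$, it gives a Whitney form of size $O(\delta^3)$ on the standard simplex, hence of size $O(\delta^2)$ on $K$.
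\end{proof}

\subsection{Darboux charts}

\begin{lemma}\label{lem:darboux}
For every $m$ there are $\eps_0,C>0$ with the following property. Let $\Omega$ be a Whitney $2$-form on $\R^4$ which is constant on the chambers cut out by $m$ linear hyperplanes, with $|\Omega-\om_0|\leq\eps\leq\eps_0$. Then there is a homeomorphism $\Phi$ of $\R^4$, linear on the chambers of a fan with at most $C$ cones, such that $\Phi^*\Omega=\om_0$ and $\|D\Phi-\Id\|\leq C\eps$.
\end{lemma}

\begin{proof}
For a random unitary basis, each of the four real coordinate vectors is uniformly distributed on the sphere. We can therefore choose unitary coordinates in which every coordinate vector makes an angle at least $\theta(m)>0$ with each of the hyperplanes. Order the coordinates as $q_2,p_2,p_1,q_1$, and let $\R^j$ be the span of the first $j$ coordinate vectors. For $j=2,3,4$ define a piecewise constant vector field $V$ on $\R^j$ by
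$$\iota_V(\Omega|_{\R^j})=\gamma_j,\qquad \gamma_2=dq_2,\quad\gamma_3=0,\quad\gamma_4=-dp_1,$$
with the normalization $dp_1(V)=1$ when $j=3$.

The field $V$ is within $O(\eps)$ of the $j$th coordinate vector. Hence it crosses each hyperplane transversally and always in the same direction. Every point lies on a unique trajectory, and this trajectory meets each hyperplane, as well as $\R^{j-1}$, exactly once. So the flow is a homeomorphism $\Theta:\R^{j-1}\times\R\to\R^j$. It is linear on each of the cones on which the sequence of crossed hyperplanes is fixed, and the number of these cones is bounded in terms of $m$.

Suppose that a trajectory crosses a hyperplane $\Pi$, where $(V,\Omega)$ changes from $(V_-,\Omega_-)$ to $(V_+,\Omega_+)$. Then $D\Theta$ is composed with the linear map which fixes $\Pi\cap\R^j$ pointwise and sends $V_-$ to $V_+$. This map is $\Id+O(\eps)$. It pulls $\Omega_+$ back to $\Omega_-$, since the two forms agree on $\Pi$ and $\iota_{V_\pm}\Omega_\pm=\gamma_j$. Therefore $D\Theta=\Id+O(\eps)$ and
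$$\Theta^*\Omega=\Omega|_{\R^{j-1}}+dt\wedge\gamma_j|_{\R^{j-1}},$$
where $t$ is the time coordinate.

Put $\Phi_1=\Id$ and $\Phi_j(x,t)=\Theta(\Phi_{j-1}(x),t)$. Then $\Phi_2$ and $\Phi_3$ pull $\Omega$ back to $dp_2\wedge dq_2$, and $p_1\circ\Phi_3=p_1$. Hence $\Phi=\Phi_4$ pulls it back to $dp_2\wedge dq_2+dp_1\wedge dq_1$.
\end{proof}

For a vertex $v$ of $K$, the tangent map of $h$ at $v$ identifies the star of $v$ with a neighborhood of the origin in $T_{h(v)}M\simeq\R^4$. Lemma \ref{lem:darboux} then applies to $\om_K$ with $\eps=O(\delta)$. It gives a PL chart $\phi_v$ on the star, with a bounded number of linear pieces, such that:
\begin{itemize}
\item[$(*)$] at each point, the one-sided differentials of $\phi_v\circ h^{-1}$ are all within $O(\delta)$ of a single unitary map.
\end{itemize}

Choose a subdivision $K'$ of $K$ on whose simplices all these charts are affine. Since the valences and the numbers of pieces are bounded, we may assume that each simplex of $K$ contains a bounded number of simplices of $K'$. To each new vertex $v$ of $K'$ we assign the chart of some vertex of the smallest simplex of $K$ containing $v$, and we denote it again by $\phi_v$.

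Let $v,w$ be vertices of a simplex $\tau$ of $K'$. In the chart $\phi_v$, translated so that the barycenter of $\tau$ is the origin, $\tau$ spans a subspace $T$. Its star spans a $T$-fan $\Delta_\tau$ with a bounded number of walls. Composing $\phi_w\phi_v^{-1}$ with the inverse of one of its affine pieces, we obtain a map
\begin{equation}\label{eq:transition}
g^\tau_{vw}\in\cC(T,\Delta_\tau),\qquad \osc(g^\tau_{vw})=O(\delta),
\end{equation}
which is the identity on one chamber. Along the interior of $\tau$ it is a normalized chart for the smoothing defined by $\phi_w$.

\section{Triangulation of symplectic four-manifolds}\label{sec:proof}

In this final section we smooth $X$ and recognize the resulting manifold. We may assume that $M$ is connected.

\subsection{Smoothing the model}

\subsubsection{Beads and jumps}

For each edge $e=[v,w]$ of $K'$ choose a \emph{bead}. By this we mean a closed round ball in the chart $\phi_v$, centered at the midpoint of $e$ and contained in the open star of $e$. We take the beads to be pairwise disjoint, and they may be as small as we like. Let $X_0$ be the complement of their interiors.

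Given a smoothing near $x\in X$, the map $h^{-1}$ has finitely many one-sided differentials $B_\sigma$ at $h(x)$, with values in the tangent space of the smoothing. We call $\max\|B_\sigma^{-1}B_{\sigma'}-\Id\|$ the \emph{jump} of the smoothing at $x$. It is an upper semicontinuous function of $x$. Let $f$ be a chart of the smoothing, written in the coordinates given by one of the $\phi_v$. By $(*)$, the jump at $x$ is $O(\delta)$ if and only if $\osc(f_x)=O(\delta)$.

\begin{prop}\label{prop:smoothing}
For small $\delta$ there is a smoothing $X'$ of $X$ whose jump is $O(\delta)$ on $X_0$. The implied constant does not depend on the beads.
\end{prop}

We first construct the smoothing near $X_0$, and then extend it over the beads.

\subsubsection{Smoothing away from the beads}

The part of the $1$-skeleton of $K'$ which lies in $X_0$ has one component for each vertex $v$. Near this component we use the chart $\phi_v$.

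Let $\tau=[u,v,w]$ be a triangle. Near the three components of $\p\tau\cap X_0$ the smoothing is given by the normalized charts $\Id$, $g^\tau_{uv}$ and $g^\tau_{uw}$. The last two can be joined to $\Id$ by paths of oscillation $O(\delta)$. If $\tau$ is Lagrangian this follows from Lemma \ref{lem:convex}. If $\tau$ is symplectic it follows from Lemma \ref{lem:small}, after adding three rays.

Consider the two segments joining midpoints of edges of $\tau$ which cut off the corners $v$ and $w$. They are disjoint in the open triangle. Choose thin disjoint bands around them which taper to the midpoints. Define a family $c$ on the open triangle which is constant off the bands and runs through the two paths across the bands. Proposition \ref{prop:extend} extends the smoothing to a neighborhood of $\tau\cap X_0$, with jump $O(\delta)$. The part of the bands which lies in $X_0$ is relatively compact in the open triangle. So we can introduce auxiliary walls as in Section \ref{sec:aux}, working only near $X_0$. We take them so thin that they meet no beads other than the three on $\p\tau$.

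For a $3$-simplex or an auxiliary wall, normalize the smoothing along the part where it is already defined. By upper semicontinuity we may assume that its tangent maps have oscillation $O(\delta)$ there. Interpolate linearly between these tangent maps and $\Id$ by means of a cut-off function. By Lemma \ref{lem:convex} this does not increase the oscillation. Proposition \ref{prop:extend} extends the smoothing once more. Together with the affine structure on the $4$-cells, this gives a smoothing near $X_0$ with jump $O(\delta)$.

\subsubsection{Filling the beads}

Let $b$ be the bead of an edge $e=[v,w]$. We work in the chart $\phi_v$. After a translation and a unitary change of coordinates, $b$ is centered at the origin, $e$ lies on the axis $E$, and $w\in E_+$. Put $g=g^e_{vw}$. The smoothing constructed so far is defined by $\Id$ near the point $\p b\cap E_-$, and by $g$ near the point $\p b\cap E_+$. By \eqref{eq:transition}, Proposition \ref{prop:edge} applies to $g$. We use the resulting map $\Psi$ as a chart near the origin.

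Choose a simplicial fan $\Sigma$, having $\overline{E_+}$ and $\overline{E_-}$ among its rays, such that:
\begin{enumerate}
\item $\Psi$ is linear on the chambers of $\Sigma$, and $\Psi_x$ is removable in $\Sigma_x$ for all $x\notin\overline{E_+}$;
\item the smoothing near $\p b$ has faults in $\Sigma$, and the tangent maps of its charts at all points $x\notin E$ are removable in $\Sigma_x$.
\end{enumerate}
Condition (1) is provided by Proposition \ref{prop:edge}. For (2), note that the faults near $\p b$ lie in finitely many hyperplanes containing $E$. At a point $x\notin E$ the tangent map belongs, up to a linear map, to one of finitely many spaces $\cC(T,\Delta)$ with $x\in T$ and $\dim T\geq2$. So it suffices to cut $\Sigma$ by these hyperplanes, and by the hyperplanes spanned by the walls given by Lemma \ref{lem:removable}(1).

We now extend the smoothing over the cells $C\cap b$, where $C\in\Sigma$, in order of increasing dimension.

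Let $C$ be a ray, $T$ its span and $\Delta$ its tangent fan. Normalize the smoothing near both ends of $C\cap b$. The linear symplectic maps fixing $T$ pointwise form a connected group. If $C=\overline{E_+}$, then the tangent maps at both ends equal $g$ up to this group. Otherwise they are removable at both ends. A path which removes one of them can be brought into $\cC(T,\Delta)$ by composing it with the inverse of its linear piece on a fixed chamber. In either case the tangent maps at the two ends are joined by a smooth path in $\cC(T,\Delta)$, and Proposition \ref{prop:extend} extends the smoothing over $C\cap b$.

Let $C$ be a symplectic $2$-dimensional cone. The smoothing is now defined along an annular collar of the boundary of $C\cap b$. Add one ray to the tangent fan, if necessary, to make the number of rays odd. By Lemma \ref{lem:odd}, the tangent maps along the collar take values in the product of a circle with a convex set. By Lemma \ref{lem:normalize} we can choose the normalized chart so that they have winding number zero around the circle. After shrinking the collar the family then extends smoothly over the cell, and hence so does the smoothing.

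The Lagrangian $2$-cells, the $3$-cells, the new auxiliary walls and the $4$-cells are treated as in Section \ref{sec:aux}. All the faults that we have introduced lie in finitely many affine hyperplanes of the simplices of $K'$. This completes the proof of Proposition \ref{prop:smoothing}. \qed

\subsection{Conclusion of the proof}

We have no control over the jump inside the beads. This is compensated for by the following theorem of Gromov and McDuff.

\begin{theorem}[{\cite[Theorem 9.4.2]{MS12}}]\label{thm:gromov}
Let $Y$ be a connected symplectic $4$-manifold which contains no symplectic sphere of self-intersection $-1$. Suppose that $Z\subset Y$ is compact, that $B\subset\R^4$ is a closed ball, and that $\iota:\R^4\setminus B\to Y\setminus Z$ is a symplectomorphism. Then for every neighborhood of $Z$ there is a symplectomorphism $Y\to\R^4$ which equals $\iota^{-1}$ outside that neighborhood.
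\end{theorem}

\subsubsection{Separating the beads}

\begin{lemma}\label{lem:balls}
There is a constant $a>0$, independent of $\delta$, such that the images under $h$ of the midpoints of the edges of $K'$ are covered by open balls of radii $r_j\in[a\delta,\delta]$ whose concentric balls of radii $10r_j$ are pairwise disjoint.
\end{lemma}

\begin{proof}
There is a bound $n$ on the number of these points in any ball of radius $\delta$. Put $a=21^{-2n}$ and start with a ball of radius $a\delta$ around each point. Whenever the tenfold enlargements of two balls meet, replace the pair by the $21$-fold enlargement of the larger one. A ball which has absorbed $k$ points has radius at most $21^{k-1}a\delta$. If $k$ ever exceeded $n$, then at the first such step we would have $k\leq2n$, and the radius would be less than $\delta$. This contradicts the choice of $n$.
\end{proof}

\subsubsection{Proof of the main theorem}

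\begin{proof}[Proof of Theorem \ref{thm:precise}]
At the center of the $j$th ball of Lemma \ref{lem:balls}, take a Darboux chart whose differential at the center is unitary. We can do this with uniform bounds, so that the charts are almost isometric at the scale $\delta$. Let $B_j(k)$ be the closed ball of radius $kr_j$ in this chart, and put $B(k)=\bigcup_jB_j(k)$. For small $\delta$ the balls $B_j(9)$ are disjoint. Choose the beads so small that $h$ maps them into the interior of $B(2)$. Let $X'$ be the smoothing given by Proposition \ref{prop:smoothing}, and let $\om'$ be its symplectic form. We will construct a symplectomorphism $M\to X'$.

The map $u=h^{-1}:M\to X'$ is Lipschitz. Embed both manifolds in Euclidean spaces, and mollify $u$ with the help of tubular neighborhoods. This gives smooth maps $u_\eta$ such that, as $\eta\to0$, we have $u_\eta\to u$ uniformly and $Du_\eta\to Du$ boundedly and almost everywhere. Near any given point, $Du_\eta$ approaches the convex hull of the one-sided differentials of $u$ at that point. Outside the interior of $B(2)$, the elements of this convex hull have the form $B_\sigma(\Id+O(\delta))$, and $B_\sigma^*\om'=\om+O(\delta)$ by Lemma \ref{lem:primitive}. By compactness, for small $\eta$ we have
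\begin{equation}\label{eq:close}
u_\eta^*\om'=\om+O(\delta)\quad\text{on }M\setminus B(2).
\end{equation}

Next, Lemma \ref{lem:primitive} gives $u^*\om'=\om+d(u^*\alpha)$ in the sense of distributions. Mollifying $u^*\alpha$ in charts gives smooth forms $\alpha_\eta$ with $|\alpha_\eta|=O(\delta^2)$ and $d\alpha_\eta\to d(u^*\alpha)$ in $L^5$. Hence the closed forms $u_\eta^*\om'-\om-d\alpha_\eta$ tend to zero in $L^5$. Their cohomology class does not depend on $\eta$ for small $\eta$, so they are exact. By Hodge theory and the embedding $W^{1,5}\subset C^0$, they have smooth primitives which tend to zero uniformly. Fixing a sufficiently small $\eta$, we obtain
$$u_\eta^*\om'=\om+d\beta,\qquad |\beta|=O(\delta^2),\qquad \mathrm{dist}(h\circ u_\eta,\Id)\leq\delta^2 .$$

By \eqref{eq:close}, the forms $\om+t\,d\beta$, $0\leq t\leq1$, are uniformly non-degenerate on $M\setminus B(2)$. The corresponding Moser vector field has size $O(\delta^2)$, while $r_j\geq a\delta$. So for small $\delta$ its time one map $\psi$ is defined on $M\setminus B(3)$. The composition
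$$\iota=u_\eta\circ\psi:M\setminus B(3)\to X'$$
is a symplectic immersion, and $h\circ\iota$ is within $O(\delta^2)$ of the inclusion.

It follows that $h\circ\iota$ has degree one over every point of $M\setminus B(4)$. Since it is an orientation-preserving local homeomorphism, each such point has exactly one preimage. Hence $\iota$ is an embedding near the closure of $M\setminus B(5)$, and $\iota(M\setminus B(5))$ contains $u(M\setminus B(6))$. The complement of $\iota(M\setminus B(5))$ in $X'$ is therefore a disjoint union of compact manifolds $Z_j\subset u(B_j(6))$ with $\p Z_j=\iota(\p B_j(5))$. Each $Z_j$ is connected, because $X'$ and $\p Z_j$ are.

Use $\iota$ to attach $\R^4\setminus B_j(5)$ to $Z_j$, and call the resulting symplectic manifold $Y_j$. It deformation retracts onto $Z_j$, which lies in the topological ball $u(B_j(6))$. Hence every class in $H_2(Y_j)$ has self-intersection zero. By Theorem \ref{thm:gromov}, there is a symplectomorphism $\R^4\to Y_j$ which agrees with the given identification outside $B_j(6)$. These maps fit together with $\iota$ to give a symplectomorphism $\Xi:M\to X'$.

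Let $\wt K$ be a subdivision of $K'$ for which the identity $|\wt K|\to X'$ is a smooth triangulation. Then $\wt h=\Xi^{-1}:|\wt K|\to M$ is a smooth triangulation with $\wt h^*\om=\om_K$. The map $h\circ\Xi$ moves the points outside $B(6)$ by $O(\delta^2)$ and sends each $B_j(6)$ into $B_j(7)$. Hence $\wt h$ is within $O(\delta)$ of $h$.
\end{proof}

Theorem \ref{thm:main} follows by applying Theorem \ref{thm:precise} to any smooth triangulation of $M$.

\end{document}
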